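\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dict}{\mathbf{\Phi}}
\newcommand{\ndict}{\mathbf{\Psi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Bernstein inequalities for arbitrary dictionaries\\
and the price of constant-time linear queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

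\begin{document}
\maketitle

\begin{abstract}
A linear data structure answers each of $M$ linear queries by combining $k$ out of $N$ stored numbers. For explicit queries, the known space lower bounds have an exponent of $M$ which decays like $1/k$. We prove that, in characteristic zero and with unrestricted coefficients, an explicit family of $0/1$ queries requires space $M^{1-o(1)}$ for every fixed $k$, and even for $k$ up to a constant times $(\log\log M)^{1/3}$. This follows from a theorem on sparse approximation: for fixed $k$ and $\eps$, any dictionary of $N$ vectors can be replaced by one of $N^{1+\eps+o(1)}$ vectors in which all the original $k$-term expansions satisfy a Bernstein inequality. The constant is $\exp(O((\log\log N)^{k-1}))$, however ill-conditioned the dictionary is. The proof combines: a) a weighting of the supports which makes their averaging operators hypercontractive; b) a recursive completion of lower frame bounds; c) a fixed point argument which removes all dependence on the size of the coefficients. We also determine, for all but the largest subpolynomial correlations, the exponent of the covering numbers asked about by Kelner, Koehler, Meka and Rohatgi.
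\end{abstract}

\noindent{\bf Keywords:} Bernstein inequality, sparse factorization, linear data structures, coherence.

\section{Introduction}\label{sec:intro}

A dictionary is economical when many vectors of interest are short linear combinations of its few atoms. Let $\dict=(\varphi_j)_{j=1}^N$ be a family of vectors in a real Hilbert space $\cH$. We write $\dict c=\sum_jc_j\varphi_j$, we let $\|c\|_0$ count the nonzero entries of $c$, and we set
\[
\Sigma_k(\dict):=\{\dict c:\ \|c\|_0\leq k\}.
\]
This set is a union of up to $\binom Nk$ subspaces. When the atoms are almost dependent, a $k$-term expansion can be nearly orthogonal to every atom, so one might expect $\Sigma_k(\dict)$ to contain far more than $N$ nearly orthogonal directions. We show that it does not, and deduce lower bounds for data structures.

\subsection{Sparse factorizations and linear data structures}

Let $\mathbf A$ be an $M\times n$ matrix over a field, with rows $f_1,\dots,f_M$. A {\em linear data structure} for $\mathbf A$, with space $N$ and query time $k$, stores $N$ linear forms of an input $z$ and recovers each entry of $\mathbf Az$ as a linear combination of $k$ of them. Equivalently \cite{DGW}, it is a dictionary of $N$ atoms such that
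\begin{equation}\label{eq:factor}
f_1,\dots,f_M\in\Sigma_k(\dict).
\end{equation}
Storing every answer gives $N=M$ and $k=1$. Counting shows that little can be saved for most matrices. The long-standing problem is to prove this for an {\em explicit} matrix, with $M$ polynomial in $n$ and entries of small bit length.

The classical cell sampling bound of Siegel \cite{Sie} is
\begin{equation}\label{eq:cell}
k=\Omega\left(\frac{\log(M/n)}{\log(N/n)}\right),
\end{equation}
which for fixed $k$ takes the form $N=\tilde\Omega(n(M/n)^{1/k})$. Dvir, Golovnev and Weinstein \cite{DGW} pointed out that nothing better than \eqref{eq:cell} was known even for linear structures. Golovnev, Gur and Shinkar \cite{GGS} then raised the exponent $1/k$ to $1/(k-1)$ for nonadaptive structures, and obtained $N\geq M-o(M)$ when $k=2$. Korten, Pitassi and Impagliazzo \cite{KPI} reached the exponent $2/k$ for even $k$ and small words. These bounds allow nonlinear decoding over a finite alphabet, but none of them excludes a large constant query time with space $n^{1.01}$, let alone $M^{0.99}$. In the group model, where the coefficients are integers, polynomial query bounds are known for linear space \cite{GPRW}.

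We are thus led to the following question: {\em is there an explicit matrix for which every constant query time forces space $M^{1-o(1)}$?} We answer it for linear structures over all fields of characteristic zero.

\subsection{Bernstein inequalities and lower frame bounds}

Over the reals, the difficulty is that the coefficients in \eqref{eq:factor} may be arbitrarily large. For a dictionary $\ndict$ of unit vectors, the size of the best coefficients is measured by
\[
\|f\|_{\ell^\tau(\ndict)}:=\inf\{\|b\|_\tau:\ \ndict b=f\},\qquad 0<\tau\leq2.
\]
A {\em Bernstein inequality} bounds this quantity by a multiple of $\|f\|_\cH$ for all sparse $f$. For $\tau=1$, it forces each sparse vector to correlate with some atom, and this limits the number of nearly orthogonal sparse vectors.

Gribonval and Nielsen \cite[Lemma 4.1]{GN} obtain Bernstein inequalities by separating two regimes. Where a lower restricted isometry bound holds, it controls the given coefficients. Elsewhere they discard these coefficients, use the canonical frame expansion, and pay a power of the dimension. The argument works when the second regime has small enough dimension. Some hypothesis on the dictionary is of course needed.

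\begin{example}
Let $\varphi_j=(e_0+\xi e_j)/\sqrt{1+\xi^2}$, with $e_0,\dots,e_N$ orthonormal and $\xi>0$. Then $f=e_1-e_2$ belongs to $\Sigma_2(\dict)$ and $\|f\|_{\ell^1(\dict)}\geq2/\xi$.
\end{example}

\subsection{Repairing an arbitrary dictionary}

We make no hypothesis on $\dict$, but allow ourselves to change the atoms. There are two obvious ways to do so. An orthonormal basis of the span of $\dict$ has at most $N$ atoms and gives the constant $\sqrt N$ for $\tau=1$. One orthonormal basis for each support gives the constant $\sqrt k$ with $k\binom Nk$ atoms. Our first theorem comes close to the size of the former and to the constant of the latter.

Throughout, $k\geq2$ is an integer, $0<\eps\leq1$, and logarithms are natural. For $X\geq16$ we put
\begin{equation}\label{eq:L}
L(k,\eps,X):=\exp\left((2^k/\eps)^{c_0k^2}(\log\log X)^{k-1}\right),
\end{equation}
where $c_0$ is an absolute constant, fixed in Appendix~\ref{app}.

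\begin{theorem}\label{th:Bernstein}
Let $\dict$ be any family of $N\geq\max(k,16)$ vectors of $\cH$, and let $L=L(k,\eps,N)$. There is a dictionary $\ndict$ of at most $LN^{1+\eps}$ unit vectors in the span of $\dict$ such that every $f\in\Sigma_k(\dict)$ can be written
\[
f=\ndict b,\qquad \|b\|_0\leq L,\qquad \|b\|_2\leq\sqrt{8k}\,\|f\|_\cH.
\]
In particular,
\begin{equation}\label{eq:Bernstein}
\|f\|_{\ell^\tau(\ndict)}\leq\sqrt{8k}\,L^{1/\tau-1/2}\|f\|_\cH,\qquad f\in\Sigma_k(\dict),\quad 0<\tau\leq2.
\end{equation}
\end{theorem}

The representations are exact, they cover every support, and no condition number appears.

\subsection{Incoherent queries need almost maximal space}

The {\em coherence} of unit vectors $f_1,\dots,f_M$ is $\mu:=\max_{x\neq y}|\ip{f_x}{f_y}|$. Small coherence alone rules out an economical factorization, even an approximate one.

\begin{theorem}\label{th:incoherent}
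Let $f_1,\dots,f_M$ be unit vectors with coherence $\mu$, where $M\geq16$, and let $L=L(k,\eps,M)$. Suppose that $\dict$ has $N$ atoms and that each $f_x$ has inner product at least $\alpha>0$ with some unit vector of $\Sigma_k(\dict)$. If $\mu\leq\alpha^2/L$, then
\[
N\geq\alpha^2M^{1-\eps}/L.
\]
\end{theorem}

The exact case \eqref{eq:factor} is $\alpha=1$. We apply it to a construction which DeVore \cite{DeV} used for compressed sensing.

\begin{example}\label{ex:poly}
Fix an integer $t\geq3$ and let $q>t$ be a prime. The rows of $\mathbf A_{q,t}$ are the indicator vectors of the graphs $\{(u,P(u)):u\in\bF_q\}$ of the polynomials $P$ over $\bF_q$ of degree less than $t$. This is a $0/1$ matrix with $n=q^2$ and $M=q^t=n^{t/2}$. A query asks for the sum of a $q\times q$ array along a curve. Distinct graphs share at most $t-1$ points, so the normalized rows have coherence at most $(t-1)/q$.
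\end{example}

\begin{theorem}\label{th:explicit}
There is an absolute constant $c>0$ with the following property. Let $t\geq3$ and $0<\delta<1$, and let the prime $q$ be large enough in terms of $t$ and $\delta$. Over any field of characteristic zero, a linear data structure for $\mathbf A_{q,t}$ with space $N\leq M^{1-\delta}$ has query time
\[
k\geq c\,(\log\log M)^{1/3}.
\]
\end{theorem}

For every fixed query time, the optimal space is therefore $M^{1-o(1)}$. In this model the exponent $1$ replaces the exponents $1/k$, $1/(k-1)$ and $2/k$ above. For $N=M^{1-\delta}$ with $\delta$ small, the right hand side of \eqref{eq:cell} is a constant, so Theorem~\ref{th:explicit} exceeds it by an unbounded factor.

\begin{remark}
Over $\bR$, linearity can be relaxed. Suppose that, on some nonempty open set of inputs, the $N$ stored numbers are differentiable functions of the input, and each answer is a differentiable function of $k$ fixed cells. The chain rule gives \eqref{eq:factor}, with the gradients of the cells at one point as atoms. This covers adaptive structures given by finite trees of arithmetic operations and comparisons: they split $\bR^n$ into finitely many semialgebraic pieces, one of which has an interior point.
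\end{remark}

\subsection{Covering numbers in sparse regression}

Let $\cN_{k,\alpha}(\dict)$ be the least number of unit vectors such that each $f\in\Sigma_k(\dict)$ satisfies $|\ip f\psi|\geq\alpha\|f\|_\cH$ for one of them, $\psi$. Kelner, Koehler, Meka and Rohatgi \cite{KKMR} introduced this number for sparse linear regression, where the Gram matrix of $\dict$ is the covariance of the design. They asked how large it can be for an arbitrary covariance. Their general bound improves on exhaustive search by a polynomial factor, to roughly $N^{k-1/2}$, and they obtain linear size when the spectrum has few outliers. Chandrasekaran, Meka and Stavropoulos \cite{CMS} later preconditioned arbitrary designs for {\em most} supports, with a doubly logarithmic dependence on the condition number. Theorem~\ref{th:Bernstein} gives the worst case exponent.

\begin{corollary}\label{cor:cover}
Fix $k\geq2$. Let $\alpha=\alpha(N)\in(0,1)$ satisfy $(\log\log N)^{k-1}=o(\log(1/\alpha))$ and $\log(1/\alpha)=o(\log N)$. Then the maximum of $\cN_{k,\alpha}(\dict)$ over all dictionaries of $N$ atoms is $N^{1+o(1)}$.
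\end{corollary}

\subsection{Method and related techniques}

In loose analogy with the two-regime argument of \cite{GN}, we complete a lower frame bound once for each subset $S$ of the $k$ positions in an expansion. The subspaces built for the proper subsets of $S$ provide a lower frame bound in most directions. We add the directions where it fails, and at the end we take the canonical frame expansion in the completed system. The main task is to show that few directions are added, so that we can afford to pay for their dimension.

Several of the tools have antecedents. For differences $\varphi_i-\varphi_j$, the role of $\ndict$ is played by a graph spanner \cite{ADDJS}. The weights of Section~\ref{sec:weights} are a form of ball growing, and the use of expansion to bound the number of exceptional eigenvalues is in the spirit of Arora, Barak and Steurer \cite{ABS}. Rescaling a sparse matrix before estimating its rank is the method of \cite{BDWY,DSW} for design matrices; see also Forster \cite{For}. In Section~\ref{sec:rank}, the cancellation of disconnected terms is modelled on the many-body analysis of Weinberg, van Winter and Hunziker \cite[Section XIII.5]{RS}, and the iteration of $L^p$ bounds goes back to Moser \cite{Mos}. None of these results is used as a black box.

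\subsection{Conclusion and discussion}

Cancellation among a bounded number of real coefficients cannot save a power of $M$ in the storage of incoherent queries. The reason is that every dictionary, after a modest enlargement, represents its $k$-term expansions stably.

The results have limits. The constant \eqref{eq:L} grows very quickly with $k$, so they say nothing about superlogarithmic query time at linear space, the regime which \cite{DGW} links to matrix rigidity. The proof uses positivity and does not apply over a fixed finite field. It also gives no efficient construction of $\ndict$. Finally, Corollary~\ref{cor:cover} does not reach constant $\alpha$: we do not know whether $L$ can be taken polylogarithmic in $N$, or even independent of $N$, for all fixed $k$ and $\eps$.

\section{Weights and hypercontractivity}\label{sec:weights}

This section involves only the supports of the expansions. We fix a nonempty finite set $\Omega_0$ and maps $i_1,\dots,i_k:\Omega_0\to\{1,\dots,N\}$. Later, $i_a(x)$ will index the $a$-th atom in the expansion labelled $x$. We set
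\[
\eta:=\eps\,2^{-k-2}\leq1/16,\qquad\rho:=\eta^{k-1}.
\]
The letters $S,T,U$ denote nonempty subsets of $[k]=\{1,\dots,k\}$.

Given $\Omega\subseteq\Omega_0$, two points $x,y\in\Omega$ are {\em $S$-neighbours} if $i_a(x)=i_a(y)$ for some $a\in S$. The connected components of this relation are the {\em $S$-cells} of $\Omega$, and $C_S(x)$ is the one containing $x$. There are at most $N$ of them. If $T\subseteq S$, each $S$-cell is a union of $T$-cells. For a measure $w$ we write $w_C(A):=w(A)/w(C)$ when $A\subseteq C$.

\subsection{An extremal weight}

\begin{lemma}\label{le:weight}
There are a set $\Omega\subseteq\Omega_0$ and a probability measure $w$ on $\Omega$ with
\begin{equation}\label{eq:spread}
|\Omega_0|^{-2}\leq w(x)\leq|\Omega_0|^{\eps-1},\qquad x\in\Omega,
\end{equation}
and with the following property. If $C$ is an $S$-cell of $\Omega$, if $A\subseteq J\subseteq C$, and if $J$ contains all $S$-neighbours of the points of $A$, then
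\begin{equation}\label{eq:expand}
w_C(A)^{1-2\eta}\leq2\,w_C(J).
\end{equation}
\end{lemma}

\begin{proof}
Put $m=|\Omega_0|$, $\theta=4\eta$ and $\beta=1+(2^k-1)\theta\leq1+\eps$. For $\Omega\subseteq\Omega_0$ and $w:\Omega\to[0,\infty)$, not yet normalized, define
\[
\cJ(\Omega,w):=-\sum_{x\in\Omega}w(x)\log w(x)-\theta\sum_T\ \sum_{C\text{ a $T$-cell of }\Omega}w(C)\log w(C).
\]
For each $\Omega$ this function is continuous and tends to $-\infty$ at infinity. We can thus choose $(\Omega,w)$ maximizing it. Since $-s\log s$ has infinite slope at $0$, the weight $w$ is positive on $\Omega$. Differentiating in $w(x)$ gives
\begin{equation}\label{eq:stationary}
-\log w(x)-\theta\sum_T\log w(C_T(x))=\beta,\qquad x\in\Omega.
\end{equation}
For any positive weight, $\cJ$ is the sum over $x$ of $w(x)$ times the left hand side of \eqref{eq:stationary}. Hence $\cJ(\Omega,w)=\beta w(\Omega)$.

The constant weight $e^{-1}m^{1/\beta-1}$ on $\Omega_0$ has $\cJ\geq\beta m^{1/\beta}/e$, as one sees by bounding the mass of each cell by the total mass. So $w(\Omega)\geq m^{1/\beta}/e$. Inserting $w(x)\leq w(C_T(x))\leq w(\Omega)$ in \eqref{eq:stationary} yields
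\[
e^{-\beta}w(\Omega)^{1-\beta}\leq w(x)\leq1/e.
\]
In particular $w(\Omega)\leq m/e$, and $m^{-\beta}\leq w(x)/w(\Omega)\leq m^{-1/\beta}$. This gives \eqref{eq:spread} after normalization.

For \eqref{eq:expand} we may assume $A\neq\emptyset$. Let $\lambda=w_C(A)^{-\theta/\beta}\geq1$. We compare $(\Omega,w)$ with $\Omega'=(\Omega\setminus J)\cup A$, weighted by $w'=w$ on $\Omega\setminus J$ and $w'=\lambda w$ on $A$. The cells of $\Omega'$ satisfy $C'_T(x)\subseteq C_T(x)$. For $x\in\Omega\setminus J$, therefore,
\[
\log w'(C'_T(x))\leq\log w(C_T(x))+\lambda\,\frac{w(A\cap C_T(x))}{w(C_T(x))}.
\]
Summed against $w(x)$, the last term gives at most $\lambda w(A)$ for each $T$. So the points of $\Omega\setminus J$ contribute at least $\beta w(\Omega\setminus J)-(\beta-1)\lambda w(A)$ to $\cJ(\Omega',w')$.

For $x\in A$ we have $w'(C'_T(x))\leq\lambda w(C_T(x))$ for every $T$. The hypothesis on $J$ gives $C'_S(x)\subseteq A$, whence the better bound $w'(C'_S(x))\leq\lambda w_C(A)\,w(C_S(x))$. By \eqref{eq:stationary}, the points of $A$ contribute at least
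\[
\lambda w(A)\big(\beta-\beta\log\lambda-\theta\log w_C(A)\big)=\beta\lambda w(A).
\]
Maximality now gives $\beta w(\Omega\setminus J)+\lambda w(A)\leq\beta w(\Omega)$, that is, $w_C(A)^{1-\theta/\beta}\leq\beta w_C(J)$. Since $\beta\leq2$, this implies \eqref{eq:expand}.
\end{proof}

\subsection{Products of averaging operators}

From now on $(\Omega,w)$ is given by Lemma~\ref{le:weight}. Let $E_T$ be the operator which replaces a function by its $w$-mean on each $T$-cell.

\begin{lemma}\label{le:hyper}
Let $W=E_{T_0}\cdots E_{T_j}$ and $S=T_0\cup\dots\cup T_j$. On each $S$-cell $C$, with norms taken with respect to $w_C$,
\[
\|Wf\|_{(1+\rho/4)p}\leq\frac6\rho\,\|f\|_p,\qquad 2\leq p<\infty.
\]
\end{lemma}

\begin{proof}
Products of the operators $E_T$, and their adjoints, preserve nonnegativity, constants and integrals. Write $s=|S|$. We first show, by induction on $j$, that
\begin{equation}\label{eq:restricted}
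\int f\cdot Wg\,dw_C\leq11^{s-1}\delta^{1+\eta^{s-1}}
\end{equation}
whenever $f,g:C\to[0,1]$ have means at most $\delta\leq1$. We may assume $\delta>0$. For $j=0$ the integral is at most $\delta^2$.

For $j\geq1$, write $W=W_1E_{T_j}$, $U=T_0\cup\dots\cup T_{j-1}$ and $g_1=E_{T_j}g$. If $U=S$, we apply the induction hypothesis to $f$ and $g_1$. Otherwise $|U|\leq s-1$. Let $J_1$ be the union of the $U$-cells in $C$ on which $f$ or $g_1$ has mean larger than $\delta^\eta$. Let $J_2=\{g_1>\delta^\eta\}$, which is a union of $T_j$-cells. Markov's inequality gives $w_C(J_1\cup J_2)\leq3\delta^{1-\eta}$. Every $S$-neighbour of a point of $J_1\cap J_2$ lies in $J_1\cup J_2$, so \eqref{eq:expand} gives
\[
w_C(J_1\cap J_2)\leq(6\delta^{1-\eta})^{1/(1-2\eta)}\leq8\delta^{1+\eta}.
\]
It follows that
\[
\int_{J_1}f\cdot W_1g_1\,dw_C=\int_{J_1}(W_1^*f)\,g_1\,dw_C\leq\delta^{1+\eta}+w_C(J_1\cap J_2)\leq9\delta^{1+\eta}.
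\]
For a $U$-cell $D\subseteq C\setminus J_1$, let $\delta_D\leq\delta^\eta$ be the larger of the means of $f$ and $g_1$ on $D$. By induction, these cells contribute at most
\[
11^{s-2}\sum_Dw_C(D)\,\delta_D^{1+\eta^{s-2}}\leq11^{s-2}\cdot2\delta\cdot\delta^{\eta^{s-1}}.
\]
Adding the two contributions proves \eqref{eq:restricted}. Its right hand side is at most $11^{k-1}\delta^{1+\rho}$.

Now let $f\geq0$ with $\|f\|_2=1$, let $y\geq1$, and put $J=\{Wf>2y\}$. Both $J$ and $\{f>y\}$ have measure at most $y^{-2}$, and $W(f\one_{f>y})>y$ on $J$. We split $f\one_{f>y}$ at the height $y^{1+\rho}$ and apply \eqref{eq:restricted} to $\one_J$ and $y^{-1-\rho}f\one_{y<f\leq y^{1+\rho}}$. This gives
\[
y\,w_C(J)\leq11^{k-1}y^{1+\rho}y^{-2-2\rho}+\int_{f>y^{1+\rho}}f\,dw_C\leq(11^{k-1}+1)\,y^{-1-\rho}.
\]
Since $11^{k-1}+1\leq1/\rho$, we obtain $w_C(J)\leq\rho^{-1}y^{-2-\rho}$. With $p_0=2+\rho/2$,
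\[
\|Wf/2\|_{p_0}^{p_0}\leq1+\frac{p_0}\rho\int_1^\infty y^{-1-\rho/2}\,dy\leq\frac7{\rho^2},
\]
so $\|Wf\|_{p_0}\leq6/\rho$. This is the case $p=2$. The general case follows from Jensen's inequality $|Wf|^{p/2}\leq W(|f|^{p/2})$.
\end{proof}

\section{Completing a lower frame bound}\label{sec:frame}

We now bring in arbitrary coefficient functions $c_1,\dots,c_k:\Omega\to\bR$. Given a multiplier $d:\Omega\to[0,1]$, consider the subspaces of $L^2(w)$
\[
V_S:=\Big\{x\mapsto d(x)\sum_{a\in S}c_a(x)\,v_a(i_a(x))\ :\ v_a\in\bR^N\Big\},
\]
and let $P_S$ be the orthogonal projection onto $V_S$. A superscript $d$ will show the dependence on $d$ when needed. Put $\gamma_s:=1-(s-1)/(2k)$, so that $1=\gamma_1>\dots>\gamma_k>1/2$. By induction on $|S|$ we define
\begin{equation}\label{eq:Q}
Q_S:=\Big(\gamma_{|S|}P_S-\sum_{T\subsetneq S}Q_T\Big)_+,\qquad R_S:=Q_S^{1/2},
\end{equation}
where $(\cdot)_+$ is the positive part of a self-adjoint operator. Thus $Q_S$ acts in the directions of $V_S$ where the earlier operators fail to give the lower bound $\gamma_{|S|}$. By construction, $Q_{\{a\}}=P_{\{a\}}$, the range of $Q_S$ lies in $V_S$, and
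\begin{equation}\label{eq:lower}
0\leq Q_S\leq R_S\leq I,\qquad \sum_{T\subseteq S}Q_T\geq\gamma_{|S|}P_S.
\end{equation}
The space $V_S$ is spanned by functions supported in single $S$-cells. Hence $P_T$, $Q_T$ and $R_T$ are block diagonal with respect to the $S$-cells whenever $T\subseteq S$. The aim of this section is the following result.

\begin{proposition}\label{prop:rank}
Let $M\geq\max(|\Omega_0|,16)$. There is a multiplier $d$ with $w(\{d=1\})\geq1/2$ such that, for every $S$, the rank of $Q_S$ on each $S$-cell is at most
\[
r(k,\eps,M):=\exp\left((2^k/\eps)^{c_1k^2}(\log\log M)^{k-1}\right),
\]
where $c_1$ is an absolute constant.
\end{proposition}

We choose $d$ in Section~\ref{sec:balance} and bound the ranks in Section~\ref{sec:rank}.

\subsection{Choice of the multiplier}\label{sec:balance}

To use Lemma~\ref{le:hyper} we need to dominate $Q_S$ by $E_S$. This fails if the range of $Q_S$ concentrates on a few points. The multiplier damps such points, for all $S$ at once.

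\begin{lemma}\label{le:balance}
There is $d:\Omega\to[0,1]$ with $w(\{d=1\})\geq1/2$ such that the following holds for every $S$ and every $r\geq1$. If $Q_S$ has rank at most $r$ on each $S$-cell, then, pointwise and for all $g$,
\begin{equation}\label{eq:dominate}
\max(|Q_Sg|,|R_Sg|)\leq2^{k+3}r^2\,E_S|g|.
\end{equation}
\end{lemma}

\begin{proof}
We write matrices in the orthonormal basis $(w(x)^{-1/2}\one_{\{x\}})_{x\in\Omega}$. Let $\Delta^d_S(x)\in[0,1]$ be the diagonal entries of $R^d_S$. When $d(x)>0$, define
\[
\Lambda^d(x):=2^{-k-1}\sum_S\frac{w(C_S(x))}{w(x)}\cdot
\frac{\Delta^d_S(x)}{\Big(1+\sum_{y\in C_S(x)}\min\big(1,\frac{d(y)}{d(x)}\big)\Delta^d_S(y)\Big)^2}.
\]

Fix $0<\xi<1$ and let $d\in[\xi,1]^\Omega$. List the points of an $S$-cell by decreasing value of $d$, and call $\Delta_1,\Delta_2,\dots$ the corresponding diagonal entries. The sum over this cell of the second fraction is at most
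\[
\sum_j\frac{\Delta_j}{(1+\Delta_1+\dots+\Delta_j)^2}\leq\int_0^\infty\frac{dz}{(1+z)^2}=1.
\]
Therefore $\int\Lambda^d\,dw\leq1/2$. On $[\xi,1]^\Omega$ multiplication by $d$ is invertible, so $P_S^d$, $R^d_S$ and $\Lambda^d$ depend continuously on $d$. By Brouwer's theorem the map
\[
d\mapsto\max\big(\xi,\min(1,\,d+1-\Lambda^d)\big)
\]
has a fixed point $d_\xi$. It satisfies $\Lambda^{d_\xi}\geq1$ where $d_\xi<1$, and $\Lambda^{d_\xi}\leq1$ where $d_\xi>\xi$. The first property gives $w(\{d_\xi=1\})\geq1/2$.

Let $\xi\to0$ along a sequence for which the set $\{d_\xi=1\}$ is constant, $d_\xi$ tends to some $d$, and each $P_S^{d_\xi}$ tends to an orthogonal projection $\tilde P_S$. Then $w(\{d=1\})\geq1/2$. Put $\Omega_+=\{d>0\}$. We claim that $\tilde P_S$ and $P_S^d$ agree on $L^2(\Omega_+)$.
\begin{itemize}
\item If $g\in V^d_S$, write $g=dg_0$ with $g_0\in V_S^{\one}$. The functions $d_\xi g_0\in V_S^{d_\xi}$ tend to $g$, so $\tilde P_Sg=g$.
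\item If $g\in L^2(\Omega_+)$ is orthogonal to $V_S^d$, then $(d/d_\xi)g$ is orthogonal to $V_S^{d_\xi}$ and tends to $g$, so $\tilde P_Sg=0$.
\end{itemize}
This proves the claim, and shows that $L^2(\Omega_+)$ reduces every $\tilde P_S$.

The operations in \eqref{eq:Q} are continuous and respect orthogonal direct sums. Hence $\Delta_S^{d_\xi}(y)\to\Delta^d_S(y)$ for $y\in\Omega_+$. If $x\in\Omega_+$ and $y\notin\Omega_+$, then $d_\xi(y)/d_\xi(x)\to0$ while $\Delta_S^{d_\xi}(y)\leq1$. It follows that $\Lambda^d(x)=\lim\Lambda^{d_\xi}(x)\leq1$ for $x\in\Omega_+$.

Suppose that $Q^d_S$ has rank at most $r$ on the $S$-cell $C$. Then $\sum_{y\in C}\Delta^d_S(y)\leq r$, so
\[
\Delta^d_S(x)\leq2^{k+1}(1+r)^2\,\frac{w(x)}{w(C)}\leq2^{k+3}r^2\,\frac{w(x)}{w(C)},\qquad x\in C\cap\Omega_+.
\]
This also holds on $C\setminus\Omega_+$, where $\Delta^d_S$ vanishes. Since $0\leq Q_S\leq R_S$, the $(x,y)$ entries of both operators are at most $2^{k+3}r^2\sqrt{w(x)w(y)}/w(C)$ in absolute value for $x,y\in C$. The corresponding entry of $E_S$ is $\sqrt{w(x)w(y)}/w(C)$, and \eqref{eq:dominate} follows.
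\end{proof}

\subsection{Counting the missing directions}\label{sec:rank}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Take $d$ from Lemma~\ref{le:balance}. Let $r_s$ be the least integer $r\geq1$ which bounds the rank of $Q_S$ on every $S$-cell, for all $|S|\leq s$. An $\{a\}$-cell is a level set of $i_a$, so $r_1=1$. Fix $S$ with $s=|S|\geq2$ and an $S$-cell $C$. All operators below are restricted to $L^2(w_C)$.

Consider the space $\mathcal X=\bigoplus_{T\subsetneq S}L^2(w_C)$, the synthesis operator $\mathbf Rv=\sum_{T\subsetneq S}R_Tv_T$, and its Gram operator $G=\mathbf R^*\mathbf R$. We have $\mathbf R\mathbf R^*=\sum_{T\subsetneq S}Q_T$. This sum has norm at most $2^k$. It has the same range as $P_S$, because it contains the terms $P_{\{a\}}$, $a\in S$. By \eqref{eq:Q}, the rank of $Q_S$ on $C$ is therefore the dimension of the spectral subspace $Y$ of $G$ for the open interval $(0,\gamma_s)$.

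For $U\subseteq S$, let $\Pi_U$ be the projection of $\mathcal X$ onto the components indexed by $T\subseteq U$, and let $G_U=\Pi_UG\Pi_U$. Note that $G_S=G$. We set
\[
h:=k(k+1)2^{k+1},\qquad \pi(z):=(1-2^{-k}z)^h,\qquad
K:=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\,\Pi_U\,\pi(G_U)\,\Pi_U.
\]
We will show that the self-adjoint operator $K$ is bounded below on $Y$, and that it is smoothing.

{\em Lower bound on $Y$.} Let $v\in Y$. As $v$ is orthogonal to the kernel of $G$, we have $v=\mathbf R^*g$ for some $g$. For $U\subsetneq S$, the vector $\Pi_Uv=(\mathbf R\Pi_U)^*g$ then lies in the range of $G_U=(\mathbf R\Pi_U)^*(\mathbf R\Pi_U)$. The nonzero eigenvalues of $G_U$ are those of $\mathbf R\Pi_U\mathbf R^*=\sum_{T\subseteq U}Q_T$. The range of this sum lies in $V_U$, so by \eqref{eq:lower} these eigenvalues belong to $[\gamma_{s-1},2^k]$. Since $\pi$ is nonnegative and decreasing on $[0,2^k]$,
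\[
\ip{Kv}v\geq\big(\pi(\gamma_s)-2^k\pi(\gamma_{s-1})\big)\|v\|^2.
\]
Now $\gamma_{s-1}-\gamma_s=1/(2k)$, so $\pi(\gamma_{s-1})/\pi(\gamma_s)\leq\exp(-h/(k2^{k+1}))\leq2^{-k-1}$. Also $\pi(\gamma_s)\geq2^{-h}$. Hence $\ip{Kv}v\geq2^{-h-1}\|v\|^2$ on $Y$. By the min-max principle, $K$ has at least $\dim Y$ eigenvalues greater than or equal to $2^{-h-1}$. In terms of the Hilbert--Schmidt norm,
\begin{equation}\label{eq:count}
\dim Y\leq2^{2(h+1)\nu}\,\|K^\nu\|_{\rm HS}^2\qquad\text{for every integer }\nu\geq1.
\end{equation}

{\em Smoothing.} For $j\geq1$, the block of $G_U^j$ with indices $(T_0,T_j)$ is the sum of the products
\begin{equation}\label{eq:word}
R_{T_0}Q_{T_1}\cdots Q_{T_{j-1}}R_{T_j}
\end{equation}
over $T_1,\dots,T_{j-1}$, subject to all of $T_0,\dots,T_j$ being proper subsets of $S$ contained in $U$. By inclusion--exclusion, the alternating sum over $U$ keeps exactly the products with $T_0\cup\dots\cup T_j=S$. The constant term of $\pi$ disappears for the same reason, as no component of $\mathcal X$ is indexed by $S$.

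Put $\kappa=2^{k+3}r_{s-1}^2$. By Lemma~\ref{le:balance}, the product \eqref{eq:word} is dominated pointwise by $\kappa^{j+1}E_{T_0}\cdots E_{T_j}$. Lemma~\ref{le:hyper} thus applies to every surviving term. In degree $j$ there are at most $2^{k(j+1)}$ terms, each with a coefficient of absolute value $\binom hj2^{-kj}$. Write $\|v\|_p$ for the $L^p(w_C)$ norm of $(\sum_Tv_T^2)^{1/2}$. Summing over $j\leq h$ gives
\begin{equation}\label{eq:smooth}
\|Kv\|_{(1+\rho/4)p}\leq\Gamma\|v\|_p\quad(p\geq2),\qquad\Gamma:=2^{k+h}\kappa^{h+1}\cdot6/\rho.
\end{equation}

{\em Iteration.} Let $\nu=\lceil8\rho^{-1}\log\log M\rceil$, so that $p_\nu:=2(1+\rho/4)^\nu\geq2\log M$. By \eqref{eq:spread}, each point of $C$ has $w_C$-mass at least $M^{-2}$. Applying \eqref{eq:smooth} $\nu$ times, we find
\[
\|K^\nu v\|_\infty\leq M^{2/p_\nu}\|K^\nu v\|_{p_\nu}\leq e\,\Gamma^\nu\|v\|_2.
\]
Each functional $v\mapsto(K^\nu v)_T(x)$ therefore has norm at most $e\Gamma^\nu$. Summing the squares of these norms over $T$ and integrating in $x$ gives $\|K^\nu\|_{\rm HS}^2\leq2^ke^2\Gamma^{2\nu}$. With \eqref{eq:count}, we conclude that
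\begin{equation}\label{eq:recursion}
r_s\leq2^ke^2\,(2^{h+1}\Gamma)^{2\nu}.
\end{equation}
Appendix~\ref{app} checks that this recursion gives $r_k\leq r(k,\eps,M)$.
\end{proof}

\section{Bernstein inequalities and space lower bounds}\label{sec:proofs}

The canonical frame expansion now gives stable representations for a substantial part of any finite set of sparse vectors.

\begin{proposition}\label{prop:round}
Let $\dict$ have $N$ atoms, and let $(f_x)_{x\in\Omega_0}$ be a nonempty finite family of unit vectors in $\Sigma_k(\dict)$. Let $M\geq\max(|\Omega_0|,16)$ and $r=r(k,\eps,M)$. There is a dictionary $\ndict$ of at most $2^krN$ unit vectors in the span of $\dict$ such that, for at least $|\Omega_0|^{1-\eps}/4$ indices $x$,
\begin{equation}\label{eq:good}
f_x=\ndict b_x,\qquad\|b_x\|_0\leq2^kr,\qquad\|b_x\|_2^2\leq8.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\dict$ spans $\cH$. Write $f_x=\sum_{a=1}^kc_a(x)\varphi_{i_a(x)}$, allowing zero coefficients. Take $(\Omega,w)$ from Lemma~\ref{le:weight} and $d$ from Proposition~\ref{prop:rank}. We let operators on $L^2(w)$ act coordinatewise on $\cH$-valued functions.

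The function $F(x)=d(x)f_x$ has norm at most $1$ in $L^2(w;\cH)$, and all its coordinates belong to $V_{[k]}$. By \eqref{eq:lower}, the frame operator $\Theta=\sum_SQ_S$ is invertible on $V_{[k]}$, with inverse of norm at most $2$. Put $g=\Theta^{-1}F$ and $F_S=Q_Sg$. Since $Q_S^2\leq Q_S$,
\[
F=\sum_SF_S,\qquad\sum_S\|F_S\|^2\leq\ip{\Theta g}g=\ip F{\Theta^{-1}F}\leq2.
\]
On an $S$-cell $C$, the coordinates of $F_S$ lie in one space of functions of dimension at most $r$. So the vectors $F_S(x)$, $x\in C$, span a subspace of $\cH$ of dimension at most $r$. Let $\ndict$ be the concatenation of orthonormal bases of these subspaces, over the at most $2^kN$ pairs $(S,C)$.

By Markov's inequality, the set where $d(x)=1$ and $\sum_S\|F_S(x)\|_\cH^2\leq8$ has $w$-measure at least $1/4$. By \eqref{eq:spread} it has at least $|\Omega_0|^{1-\eps}/4$ points. At such a point $f_x=\sum_SF_S(x)$, and expanding each term in the basis attached to $(S,C_S(x))$ gives \eqref{eq:good}.
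\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Bernstein}]
Choose an orthonormal basis of the span of each set of $k$ atoms. This gives at most $k\binom Nk\leq N^k$ unit vectors of $\Sigma_k(\dict)$. Apply Proposition~\ref{prop:round} to them with $M=N^k$ and with $\eps'=\eps/k$ in place of $\eps$. Remove the vectors satisfying \eqref{eq:good}, and repeat until none is left.

If $m$ vectors remain, a round removes at least $m^{1-\eps'}/4$ of them. By concavity, this lowers $m^{\eps'}$ by at least $\eps'/4$. There are thus at most $4kN^\eps/\eps$ rounds. The concatenation $\ndict$ of the resulting dictionaries has at most $(4k/\eps)2^krN^{1+\eps}$ atoms, where $r=r(k,\eps/k,N^k)$.

Any $f\in\Sigma_k(\dict)$ is a combination of at most $k$ orthonormal vectors of our list, with coefficients of $\ell^1$ norm at most $\sqrt k\|f\|_\cH$. Combining their representations gives $f=\ndict b$ with $\|b\|_0\leq k2^kr$ and $\|b\|_2\leq\sqrt{8k}\|f\|_\cH$. By \eqref{eq:absorb} we have $(4k/\eps)2^kr\leq L$. H\"older's inequality then gives \eqref{eq:Bernstein}.
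\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:incoherent}]
Choose unit vectors $g_x\in\Sigma_k(\dict)$ with $\ip{f_x}{g_x}\geq\alpha$, and apply Proposition~\ref{prop:round} to them. Put $B=(2^{k+3}r(k,\eps,M))^{1/2}$, so that $2B^2\leq B^4\leq L$ by \eqref{eq:absorb}. We obtain a dictionary $\ndict$ of at most $B^2N/8$ atoms, with $\|g_x\|_{\ell^1(\ndict)}\leq B$ for at least $M^{1-\eps}/4$ indices $x$. For each of these, some atom $\psi$ satisfies $|\ip{f_x}\psi|\geq\alpha/B$.

Suppose that one atom serves $j$ indices. The Gram matrix of the corresponding $f_x$ has norm at most $1+j\mu$, so $j\alpha^2/B^2\leq1+j\mu$. Since $\mu\leq\alpha^2/(2B^2)$, we get $j\leq2B^2/\alpha^2$. Therefore
\[
\frac{M^{1-\eps}}4\leq\frac{2B^2}{\alpha^2}\cdot\frac{B^2N}8\leq\frac{LN}{4\alpha^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:explicit}]
The entries of a factorization generate a finitely generated extension of $\mathbb Q$, which embeds in $\mathbb C$. The rows of $\mathbf A_{q,t}$ are real, so taking real parts gives a real factorization with $2N$ atoms and sparsity $2k$.

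Suppose that $k<c(\log\log M)^{1/3}$, and put $L=L(2k,\delta/2,M)$. By \eqref{eq:L},
\[
\log\log L\leq4c_0k^2\big(2k+\log(2/\delta)\big)+2k\log\log\log M.
\]
If $8c_0c^3\leq1/4$, the right hand side is at most $\frac12\log\log M$ for $M$ large in terms of $\delta$. Then $L\leq\exp(\sqrt{\log M})$. For large $q$, the coherence in Example~\ref{ex:poly} is at most $tM^{-1/t}\leq1/L$. Theorem~\ref{th:incoherent} with $\alpha=1$ gives $2N\geq M^{1-\delta/2}\exp(-\sqrt{\log M})$. For large $q$ this contradicts $N\leq M^{1-\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Fix $\eps$ and take $\ndict$ from Theorem~\ref{th:Bernstein}. For $f\in\Sigma_k(\dict)$,
\[
\|f\|_\cH^2\leq\|f\|_{\ell^1(\ndict)}\max_{\psi\in\ndict}|\ip f\psi|\leq\sqrt{8kL}\,\|f\|_\cH\max_{\psi\in\ndict}|\ip f\psi|.
\]
For large $N$ we have $\alpha\leq(8kL)^{-1/2}$, and hence $\cN_{k,\alpha}(\dict)\leq LN^{1+\eps}=N^{1+\eps+o(1)}$. Conversely, if $\dict$ is orthonormal, a unit vector has correlation at least $\alpha$ with at most $\alpha^{-2}$ atoms. In that case $\cN_{k,\alpha}(\dict)\geq\alpha^2N=N^{1-o(1)}$.
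\end{proof}

\appendix
\section{The constants}\label{app}

Here $\lesssim$ hides absolute constants only. From $\eta^{-1}\geq2^{k+2}$ we get $k\leq\eta^{-1}$, $h\leq\eta^{-2}$ and $\log(1/\rho)\leq\eta^{-2}$. With $\Gamma$ as in \eqref{eq:smooth},
\[
\log(2^{h+1}\Gamma)\lesssim h(k+\log r_{s-1})+\log(1/\rho)\lesssim\eta^{-3}(1+\log r_{s-1}).
\]
Since $M\geq16$, we have $\log\log M\geq1$ and $\nu\lesssim\eta^{1-k}\log\log M$. So \eqref{eq:recursion} gives
\[
1+\log r_s\leq c_2\,\eta^{-k-2}(\log\log M)(1+\log r_{s-1})
\]
for an absolute constant $c_2$. Starting from $r_1=1$, we obtain $\log r_k\leq(c_2\eta^{-k-2}\log\log M)^{k-1}$. As $\eta^{-1}\leq(2^k/\eps)^2$, this is the bound of Proposition~\ref{prop:rank} for a suitable $c_1$.

Finally, $k2^k/\eps\leq(2^k/\eps)^2$ and $\log\log(N^k)\leq k\log\log N$. A large enough absolute constant $c_0$ in \eqref{eq:L} therefore ensures, for all $N,M\geq16$,
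\begin{equation}\label{eq:absorb}
\frac{4k}\eps\,2^k\,r(k,\eps/k,N^k)\leq L(k,\eps,N),\qquad
\big(2^{k+3}r(k,\eps,M)\big)^2\leq L(k,\eps,M).
\end{equation}

\end{document}
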